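\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\usepackage[round,authoryear]{natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\fat}{\mathrm{fat}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Expe}{\mathbb{E}}
\newcommand{\calP}{\mathcal{P}}

\title{\bf Failure of the Erd\H{o}s--Hajnal property under bounded fat-shattering dimension via supermajority cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Graphs of bounded VC-dimension have cliques or independent sets of polynomial size. We show that the real-valued version of this theorem is false, already for the margins of an election. For every quota $q\in(1/2,1)$, the largest set free of $q$-majority cycles that can be guaranteed among $n$ candidates has size $n^{(\log\log n)^{-\Theta(1)}}$. It follows that the Erd\H{o}s--Hajnal property fails for kernels whose fat-shattering dimension is bounded at every scale, and for partial graphs of VC-dimension at most five. The construction also disproves the Harutyunyan--McDiarmid conjecture for the directed triangle, and for digraphs of any fixed directed girth.
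\end{abstract}

\section{Introduction}

Many relations between pairs of objects arise by averaging simple comparisons. Elections, paired comparison experiments and ensembles of classifiers all have this form. A basic question of Ramsey theory is how much of the order present in each comparison survives the averaging on a large subset. We study it in the following model. A \emph{profile} on a set $V$ of $n$ candidates is a list of $k$ voters, where voter $v$ is given by a ranking $r_v:V\to[n]$, a bijection in which smaller values are preferred. The \emph{margin kernel} of the profile is
\begin{equation}\label{eq:margin}
M(x,y)=\frac1k\sum_{v=1}^k\sign\bigl(r_v(y)-r_v(x)\bigr),\qquad x,y\in V.
\end{equation}
For $q\in[1/2,1)$, the \emph{$q$-majority digraph} has an arc $x\to y$ when more than a fraction $q$ of the voters prefer $x$ to $y$, that is, when $M(x,y)>2q-1$. Let $a_q(n)$ be the largest integer such that every such digraph on $n$ candidates, with any number of voters, has an acyclic set of that size. At $q=1/2$ every tournament occurs \citep{McG}, and $a_{1/2}(n)$ is logarithmic. Our aim is to decide whether $a_q(n)$ is polynomial in $n$ for a fixed $q>1/2$.

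Two lines of earlier work point to a positive answer. The first concerns forbidden substructures. \citet{EH} conjectured that excluding an induced subgraph forces a clique or independent set of polynomial size. Harutyunyan and McDiarmid proposed a directed version: for every oriented graph $H$ there is $c>0$ such that every $H$-free oriented graph on $n$ vertices has an acyclic set of size $n^c$. This conjecture is recorded by \citet{HLNT}, who note that it is open even when $H$ is the directed triangle. In that case they bound the dichromatic number by a superpolynomial function of the independence number. A $2/3$-majority digraph has no directed triangle, so the conjecture predicts that $a_{2/3}(n)$ is polynomial. For a fixed odd number $k$ of voters, polynomial acyclic sets exist even at $q=1/2$. \citet{MSW} obtained an exponent that is exponentially small in $k$, and \citet{SY} improved it to order $1/k$.

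The second line concerns combinatorial dimension. \citet{FPS} proved that graphs of bounded VC-dimension have a clique or independent set of size $\exp\{(\log n)^{1-o(1)}\}$. The polynomial bound, conjectured by them and in model-theoretic form by \citet{CST}, was proved by \citet{NSS}. In dimension $d$, the exponent was improved to $(Cd)^{-d}$ by \citet{SWZ}, and to the optimal order $1/d$ in \citet{SST}. For real-valued functions, the part of the VC-dimension is played by the fat-shattering dimension \citep{KS}. Its finiteness at all scales characterizes the uniform law of large numbers \citep{ABCH}, and it is the form that NIP takes in continuous logic \citep{BY}. Margin kernels have fat-shattering dimension $O(\gamma^{-2})$ at scale $\gamma$, whatever the number of voters.

This leads to the real-valued form of the Fox--Pach--Suk problem. Suppose that a symmetric kernel has bounded fat-shattering dimension at every scale, and fix $t$ and $\eps>0$. Must there be a set of polynomial size on which all off-diagonal values are at least $t-\eps$, or all are at most $t+\eps$? We have not found this stated as a conjecture. The theorems for graphs do not answer it, because thresholding such a kernel can give a graph of unbounded VC-dimension. The same question arises for the partial concept classes of \citet{AHHM}.

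A small example shows what has to be built. Take $g$ candidates and the $g$ cyclic shifts of one ranking. They form a directed cycle in which every arc has the support of a fraction $1-1/g$ of the voters. A negative answer needs a profile in which such a cycle appears in \emph{every} set of $n^{o(1)}$ candidates. Lexicographic powers of a fixed profile cannot achieve this, since they keep a fixed positive exponent.

We make two contributions. First, we construct profiles in which every set of $n^{(\log\log n)^{-1+o(1)}}$ candidates contains an approximate copy of every election on $g$ candidates. This gives a negative answer to the real-valued and partial questions, and disproves the Harutyunyan--McDiarmid conjecture for the directed triangle. Second, we prove a lower bound for arbitrary symmetric or antisymmetric kernels in terms of their fat-shattering dimension. For elections it shows that a power of $\log\log n$ is the true loss in the exponent.

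We use the following notation. We write $[n]=\{1,\dots,n\}$, $\log$ for the binary logarithm and $\ln$ for the natural one. A \emph{kernel} on $V$ is a function $f:V\times V\to[-1,1]$. Distances between probability distributions are in total variation. We set
\[
\delta_n=\frac{(\log\log\log n)^2}{\log\log n}.
\]

Section~\ref{sec:main} describes the construction and states the two main theorems. Section~\ref{sec:digraphs} applies them to elections and digraphs, and Section~\ref{sec:kernels} to symmetric kernels and partial graphs. Section~\ref{sec:disc} lists what remains open. The theorems are proved in Section~\ref{sec:proofs}, and the lemmas in the supplementary material that follows it.

\section{Main results}\label{sec:main}

\subsection{Fat-shattering dimension of margin kernels}

\begin{definition}[\citealp{KS}]
A kernel $f$ \emph{$\gamma$-shatters} a set $Y\subset V$ at levels $s:Y\to\mathbb R$ if for every $E\subset Y$ there is $x\in V$ with
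\[
f(x,y)\ge s(y)+\gamma\quad(y\in E),\qquad f(x,y)\le s(y)\quad(y\in Y\setminus E).
\]
The largest size of a set that is $\gamma$-shattered at some levels is denoted by $\fat_f(\gamma)$.
\end{definition}

The kernel $M$ in \eqref{eq:margin} is antisymmetric. When $V=[n]$, it has the symmetric companion
\begin{equation}\label{eq:sym}
F(x,y)=\sign(y-x)\,M(x,y),
\end{equation}
which measures how well the voters agree with the natural order on the pair $\{x,y\}$.

\begin{lemma}\label{lem:fat}
For every profile on $[n]$ and every $\gamma\in(0,2]$, we have $\fat_M(\gamma)\le64/\gamma^2$ and $\fat_F(\gamma)\le256/\gamma^2$.
\end{lemma}

\subsection{A multiscale profile}\label{sec:construction}

Our candidates will be long words, and each voter will compare blocks of these words through a hash function. The property that we need from a hash function is the following.

\begin{definition}
Let $\Gamma$ be a finite set. A nonempty set $X\subset\Gamma^R$ is \emph{bushy} if its projection to the first $R-1$ coordinates has at most $|X|/R$ elements.
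\end{definition}

\begin{lemma}[Hashing bushy sets]\label{lem:hash}
Let $|\Gamma|=2^a$ with $a\ge3$, let $R\ge3$, and let $Z$ be a nonempty finite set. There is a map $h:\Gamma^R\to Z$ such that $|h(X)|\ge2^{-3a}|Z|$ for every bushy set $X$ with $|X|\ge|Z|$.
\end{lemma}

The loss $2^{-3a}$ depends on the size of a single coordinate, and not on $R$ or $Z$.

Fix an integer $g\ge2$ and $\eps\in(0,1)$. We choose the parameters as follows.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $Q$ is a power of two with $Q\ge4g/\eps$, and $K$ is an integer with $K\ge(8g/\eps)^2$ and $K\ge4\,g!/\eps$. Put $\kappa=K\log Q+1$.
\item\label{A2} $R$ is a power of two with $R\ge\max\{4,g\}$. Put
\[
A=R^2,\qquad J=\lceil 8R\ln R/\eps\rceil,\qquad \beta=\frac{8\kappa}{\eps R}.
\]
\item\label{A3} $T$ is a positive multiple of $R^J$.
\end{enumerate}
The numbers in \ref{A1} depend only on $g$ and $\eps$, while $R$ and $T$ will grow with $n$.

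Let $\Sigma=[2^A]$. The candidates are the words in $\Sigma^T$, listed in lexicographic order. For $0\le i\le J$, cut the set of positions $[T]$ into consecutive intervals of length $R^i$, called \emph{$i$-blocks}. For $i\in[J]$, an $i$-block consists of $R$ \emph{sub-blocks}, which are $(i-1)$-blocks. Put
\[
a_i=AR^{i-1},\qquad D_i=Ka_i.
\]
Lemma~\ref{lem:hash} with $\Gamma=\Sigma^{R^{i-1}}$ and $a=a_i$ gives a map
\[
h_i:\Sigma^{R^i}\longrightarrow\{0,\dots,Q-1\}^{D_i}.
\]

For $i\in[J]$ and $r\in[D_i]$, the voter $(i,r)$ orders $\Sigma^{R^i}$ by increasing value of the $r$-th coordinate of $h_i$, breaking ties in a fixed way. This voter compares two candidates by applying that order to the first $i$-block in which they differ, which defines a linear order on $\Sigma^T$. The profile contains $R^{J-i}$ copies of the voter $(i,r)$. Hence each \emph{scale} $i\in[J]$ holds exactly a fraction $1/J$ of the voters.

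\begin{theorem}[Universality of large subsets]\label{thm:upper}
Fix $g\ge2$ and $\eps\in(0,1)$. There is $C=C(g,\eps)$ such that, for all sufficiently large $n$, some profile on $[n]$ with at most $C\log n\,\log\log\log n$ voters has the following property. Let $S\subset[n]$ with $|S|\ge n^{C\delta_n}$, and let $\pi$ be any probability distribution on the rankings of $[g]$. Then there are $x_1<\dots<x_g$ in $S$ such that the ranking of $(x_1,\dots,x_g)$ by a uniformly random voter has a law within $\eps$ of $\pi$.
\end{theorem}

\begin{remark}\label{rmk:upper}
A set of words can escape the voters of scale $i$ by giving up all branching in the last sub-block of each $i$-block and using that sub-block to steer the hash. This costs only a fraction $1/R$ of the positions. To escape a fixed proportion of the voters, the set must pay at a fixed proportion of the scales, and then almost no positions are left. The proof combines this observation with three familiar devices. Passing to a regular subtree is standard in discretized geometric measure theory \citep[see][]{Bou}. Counting the scales with a hole by entropy is the local entropy method for porous measures \citep[see][]{Shm}. Finding a prescribed configuration in large sets by concentration of measure goes back at least to \citet{BE}.
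\end{remark}

\subsection{Large hierarchical subsets}

For the opposite direction we use an approximate, real-valued version of a cograph.

\begin{definition}
A nonempty set $S\subset V$ is \emph{$\eps$-hierarchical} for a kernel $f$ if $|S|=1$, or if $S$ is the disjoint union of two $\eps$-hierarchical sets $S_0,S_1$ and there is a number $c$ with $|f(x,y)-c|\le\eps$ for all $x\in S_0$ and $y\in S_1$.
\end{definition}

\begin{theorem}[Lower bound]\label{thm:lower}
Let $f$ be a symmetric or antisymmetric kernel on $n\ge16$ points, and let $\eps\in(0,1]$. Put
\[
L=\lceil\log\log n\rceil,\quad \gamma=\frac{\eps}{16L^2},\quad d=\max\{1,\fat_f(\gamma)\},\quad W=\max\{128,d,\lceil1/\gamma\rceil\}.
\]
Then there is an $\eps$-hierarchical set of size at least $n^{\theta}$, where $\theta=1/(44\,dL\log W)$.
\end{theorem}

\begin{remark}
The proof refines a partition of $V$ along a dyadic schedule and samples a random binary tree from it. Each refinement comes from a maximal packing, as in the regularity lemma of \citet{FPS}. The size of the packing is bounded by the method of \citet{MV} and \citet{RV}, which counts shattered sets together with their levels. We include a proof of the version that we use.
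\end{remark}

\section{Supermajority cycles and digraphs of large girth}\label{sec:digraphs}

\begin{corollary}\label{cor:vote}
For every $q\in(1/2,1)$ there are $c,C>0$ such that, for all sufficiently large $n$,
\[
\frac{c}{(\log\log n)^5\,\log\log\log n}\ \le\ \frac{\log a_q(n)}{\log n}\ \le\ \frac{C\,(\log\log\log n)^2}{\log\log n}.
\]
\end{corollary}

\begin{proof}
Choose $g\ge3$ and $\eps>0$ with $1-1/g-\eps>q$. Apply Theorem~\ref{thm:upper} with $\pi$ uniform on the $g$ cyclic shifts of the natural ranking. Every set of at least $n^{C\delta_n}$ candidates then contains a cycle $x_1\to\dots\to x_g\to x_1$ of the $q$-majority digraph.

For the lower bound, apply Theorem~\ref{thm:lower} to $M$ with $\eps=2q-1$. Lemma~\ref{lem:fat} gives $d=O(L^4)$ and $\log W=O(\log L)$. Consider a split $S_0\cup S_1$ of a hierarchical set. If its constant is nonnegative, there is no arc from $S_1$ to $S_0$. Otherwise there is no arc from $S_0$ to $S_1$. By induction the set is acyclic.
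\end{proof}

\begin{corollary}\label{cor:girth}
For every $\ell\ge3$ there is $C$ such that, for all sufficiently large $n$, some oriented graph on $n$ vertices has no directed cycle of length at most $\ell$ and no acyclic set of size at least $n^{C\delta_n}$. In particular, the Harutyunyan--McDiarmid conjecture fails for every $H$ that contains a directed cycle.
\end{corollary}

\begin{proof}
Take the digraph from the first part of the previous proof with $q=1-1/\ell$. Each arc is opposed by less than a fraction $1/\ell$ of the voters. So for any set of at most $\ell$ arcs, some voter supports them all, and they do not form a cycle.
\end{proof}

These digraphs have independence number $n^{o(1)}$ and dichromatic number $n^{1-o(1)}$. Thus the bound of \citet{HLNT} for digraphs without directed triangles cannot be made polynomial.

\section{Symmetric kernels and partial graphs}\label{sec:kernels}

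\begin{corollary}\label{cor:kernel}
For every $\eps\in(0,1)$ there is $C$ such that, for all sufficiently large $n$, some symmetric kernel $F$ on $[n]$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\fat_F(\gamma)\le256/\gamma^2$ for every $\gamma\in(0,2]$.
\item Every set of at least $n^{C\delta_n}$ points contains two distinct points with $F\ge1-\eps$ and two distinct points with $F\le-1+\eps$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:upper} with $g=2$, accuracy $\eps/2$ and the two point masses $\pi$. Define $F$ by \eqref{eq:sym} and use Lemma~\ref{lem:fat}.
\end{proof}

Here too the loss has the right form. Suppose that a symmetric kernel satisfies (a), fix $t$ and $\eps$, and take the set $S$ given by Theorem~\ref{thm:lower}. Join two points of $S$ when the constant of the split that separates them is at least $t$. The resulting graph is a cograph, so it has a clique or independent set of size at least $|S|^{1/2}\ge n^{(\log\log n)^{-5-o(1)}}$. On that set the off-diagonal values are all at least $t-\eps$, or all at most $t+\eps$.

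A \emph{partial graph} colours some pairs of vertices red or blue and leaves the others uncoloured. Following \citet{AHHM}, a set $Y$ is \emph{shattered} if for every $E\subset Y$ some vertex is joined in red to all of $E$ and in blue to all of $Y\setminus E$. The VC-dimension is the largest size of a shattered set.

\begin{corollary}\label{cor:partial}
There is an absolute constant $C$ such that, for all sufficiently large $n$, some partial graph on $n$ vertices has VC-dimension at most $5$, and every set of at least $n^{C\delta_n}$ vertices contains both a red pair and a blue pair.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:upper} with $g=2$ and $\eps=1/400$. Colour a pair $x<y$ red if at least a fraction $1-\eps$ of the voters prefer $x$, and blue if at least that fraction prefer $y$. Every set of the stated size contains both colours.

Suppose that a set $Y$ of six vertices is shattered. This involves $64$ vertices outside $Y$ and $384$ coloured pairs. Since $384\eps<1$, one voter sides with the majority on all these pairs. The colours from any of the $64$ vertices to $Y$ are then determined by its position relative to $Y$ in the natural order and in that voter's order. This allows at most $7^2<64$ patterns, a contradiction.
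\end{proof}

\section{Discussions}\label{sec:disc}

We have shown that polynomial Ramsey bounds need not survive averaging, even when the averaged relations are linear orders and a fixed error is tolerated. For supermajority rule with any fixed quota, the exponent tends to zero like a negative power of $\log\log n$.

We have not determined that power: Corollary~\ref{cor:vote} places it between $1$ and $5$. The lower bound divides the tolerance equally among the scales and then loses again in the packing estimate, so it seems the more likely place for an improvement. Theorem~\ref{thm:lower} uses the dimension at a small scale, and it does not apply to general partial graphs or to general digraphs of large girth. For those, much smaller bounds than ours may hold. Our results also leave open the best exponent for simple majority as a function of the number of voters.

\section{Proof of Theorems \ref{thm:upper} and \ref{thm:lower}}\label{sec:proofs}

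\subsection{Some technical lemmas}

The first three lemmas serve Theorem~\ref{thm:upper} and use the parameters \ref{A1}--\ref{A3}. A \emph{prefix of $S$} is an initial segment of a word in $S$.

\begin{lemma}[Regular subtree]\label{lem:regular}
Every nonempty $S\subset\Sigma^T$ has a subset $S'$ with $|S'|\ge|S|\,\{R(A+1)\}^{-T}$ and the following property. There are integers $b_1,\dots,b_T\in\{0\}\cup[\log R,A]$ such that, for each $t\in[T]$, every prefix of $S'$ of length $t-1$ extends to exactly $2^{b_t}$ prefixes of $S'$ of length $t$.
\end{lemma}

We call $b_t$ the \emph{weight} of the position $t$. The weight of a set of positions is the sum of their weights. Let $B_i(t)$ be the $i$-block containing $t$. A scale $i\in[J]$ is \emph{good for $t$} if
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} the last sub-block of $B_i(t)$ has positive weight, and
\item\label{G2} the part of $B_i(t)$ to the right of $B_{i-1}(t)$ has weight at least $(\kappa-1)a_i$.
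\end{enumerate}

\begin{lemma}[Choice of a position]\label{lem:position}
Let $b_1,\dots,b_T\in[0,A]$ with $\sum_tb_t\ge\beta AT$. There is a position $t$ with $b_t>0$ for which all but at most $\eps J/4$ scales are good.
\end{lemma}

\begin{lemma}[Prescribing the rankings]\label{lem:match}
Let $a\ge1$ be an integer and $D=Ka$. Let $Y_1,\dots,Y_g\subset\{0,\dots,Q-1\}^D$ each have at least $2^{-3a}Q^D$ elements, and let $\pi$ be a distribution on the rankings of $[g]$. There are $y^{s}\in Y_s$, $s\in[g]$, such that for a uniformly random $r\in[D]$ the ranking of $[g]$ by increasing value of $y^{s}_r$ has a law within $3\eps/4$ of $\pi$, however ties are broken.
\end{lemma}

The last lemma serves Theorem~\ref{thm:lower} and uses its notation.

\begin{lemma}[Partition into similar rows]\label{lem:partition}
Let $\nu$ be a probability measure on $V$, let $w\ge W$ be an integer, and put $\eta=\eps/(2L)$. There is a partition of $V$ into at most $w^{10d}$ classes such that any $x,x'$ in the same class satisfy
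\[
\nu\bigl\{y:|f(x,y)-f(x',y)|>\eta\bigr\}\le2/w.
\]
\end{lemma}

\subsection{Proof of Theorem \ref{thm:upper}}

We first prove the stated property for the profile of Section~\ref{sec:construction} and every $S\subset\Sigma^T$ with
\begin{equation}\label{eq:size}
|S|\ge2^{2\beta AT}.
\end{equation}
Take $S'$ and $(b_t)$ from Lemma~\ref{lem:regular}. Since $\beta A\ge8R\ge\log\{R(A+1)\}$, we have
\[
\sum_tb_t=\log|S'|\ge\beta AT.
\]
Let $t$ be the position given by Lemma~\ref{lem:position}, and write $B_i=B_i(t)$.

Because $2^{b_t}\ge R\ge g$, there are $g$ prefixes of $S'$ of length $t$ that agree before $t$ and have distinct letters at $t$. Number them in increasing order of that letter. We extend them in stages to words $x_1<\dots<x_g$ of $S'$. Before stage $i\in[J]$ the prefixes reach the end of $B_{i-1}$, and stage $i$ extends them to the end of $B_i$.

Any two of the final words first differ at $t$. So the first $i$-block in which they differ is $B_i$, and the voters of scale $i$ rank them by their contents on $B_i$ alone. These rankings are fixed at stage $i$ and are not affected by later stages.

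If the scale $i$ is not good for $t$, extend the prefixes arbitrarily within $S'$. Suppose that it is good. For $s\in[g]$, let $X_s\subset\Sigma^{R^i}$ be the set of contents on $B_i$ of the words of $S'$ that extend the $s$-th prefix. By regularity and \ref{G2},
\[
|X_s|\ge2^{(\kappa-1)a_i}=Q^{D_i}.
\]
Condition \ref{G2} also shows that the last sub-block of $B_i$ lies to the right of $B_{i-1}$. By \ref{G1} this sub-block has positive weight, hence weight at least $\log R$. Each element of the projection of $X_s$ to the first $R-1$ sub-blocks therefore has at least $R$ extensions in $X_s$. Thus $X_s$ is bushy, and the choice of $h_i$ gives
\[
|h_i(X_s)|\ge2^{-3a_i}Q^{D_i},\qquad s\in[g].
\]
Apply Lemma~\ref{lem:match} to the sets $Y_s=h_i(X_s)$. Extend the $s$-th prefix by an element of $X_s$ whose hash is $y^s$. Then the ranking by a uniformly random voter of scale $i$ has a law within $3\eps/4$ of $\pi$.

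After stage $J$, complete the prefixes arbitrarily to words of $S'$. All scales hold the same number of voters, and at most a fraction $\eps/4$ of the scales are not good. The law of the ranking by a uniformly random voter is therefore within $3\eps/4+\eps/4=\eps$ of $\pi$.

It remains to choose $R$ and $T$. Given a large $n$, let $R$ be the largest power of two with $AR^J\le\log n$. Let $T$ be the least multiple of $R^J$ with $AT\ge\log n$. Then $n\le2^{AT}\le n^2$. Restrict the profile to any $n$ words, and identify them with $[n]$ in lexicographic order. Every subset of size at least $n^{4\beta}$ satisfies \eqref{eq:size}.

We have $R\le J\le\log\log n$, and the maximality of $R$ gives $\log\log n=O(R\log^2R)$. Hence $\beta=O(1/R)=O(\delta_n)$. The number of voters is
\[
JD_J=JKAR^{J-1}\le(JK/R)\log n=O(\log n\,\log\log\log n).
\]
All implied constants depend only on $g$ and $\eps$. \qed

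\subsection{Proof of Theorem \ref{thm:lower}}

Put $\Lambda=\log n/(11dL\log W)$, so that $n^\theta=2^{\Lambda/4}$. If $\Lambda<2$, any two points form a hierarchical set of the required size. Otherwise let $H=2^j$ be the largest power of two with $H\le\Lambda$. Then $1\le j\le L$, and it suffices to find an $\eps$-hierarchical set of size at least $2^{H/2}$.

\paragraph{Nested partitions.}
For $i\in[H]$, let $\lambda(i)$ be the largest power of two dividing $i$. We define nested partitions $\calP_0=\{V\},\calP_1,\dots,\calP_H$, and write $\calP_i(x)$ for the cell of $\calP_i$ containing $x$.

Let $U\in\calP_{i-1}$ and $\lambda=\lambda(i)$. Let $\nu$ be the average, over $i-\lambda\le s<i$, of the uniform measures on the cells of $\calP_s$ containing $U$. Split $U$ by the partition that Lemma~\ref{lem:partition} gives for $\nu$ and $w=W^\lambda$. Doing this for every $U$ defines $\calP_i$. If $\calP_i(x)=\calP_i(x')$, $i-\lambda\le s<i$, and $y$ is uniform on $\calP_s(x)$, then
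\begin{equation}\label{eq:close}
\Prob\bigl(|f(x,y)-f(x',y)|>\eta\bigr)\le2\lambda W^{-\lambda}.
\end{equation}
Since $\sum_{i\le H}\lambda(i)=H(j/2+1)\le HL$, we also have
\begin{equation}\label{eq:cells}
4^H|\calP_H|\le4^HW^{10dHL}\le W^{11dHL}\le n.
\end{equation}

\paragraph{A random tree.}
Label the nodes of the complete binary tree of depth $H$ as follows. The root receives a uniform point of $V$. If a node $u$ of depth $i<H$ has label $x_u$, its children $u0$ and $u1$ receive independent uniform points of $\calP_i(x_u)$. All labels below $u$ then lie in $\calP_i(x_u)$.

Let $z$ be a node of depth $s<H$, and condition on $x_z$. The subtrees rooted at $z0$ and $z1$ are independent. Each of their labels is uniform on $\calP_s(x_z)$, because resampling a uniform point inside its cell of a finer partition keeps it uniform.

\paragraph{Checkpoints and conflicts.}
For $0\le s<H$, define the \emph{checkpoints of $s$} by $i_0=s+1$ and $i_{r+1}=i_r+\lambda(i_r)$, as long as $i_r<H$. We have $i_{r+1}\le H$ and $\lambda(i_{r+1})\ge2\lambda(i_r)$. So the sequence reaches $H$ in at most $j$ steps, and induction on $r$ gives
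\begin{equation}\label{eq:check}
i_r-\lambda(i_r)\le s<i_r,\qquad i_{r+1}-s\le2\lambda(i_r).
\end{equation}

Let $u,v$ be nodes of depth $i_{r+1}$ whose last common ancestor has depth $s$, and let $u',v'$ be their ancestors of depth $i_r$. We say that $u$ and $v$ \emph{conflict} if
\[
|f(x_u,x_v)-f(x_{u'},x_{v'})|>2\eta.
\]
No other pairs conflict. As $f$ is symmetric or antisymmetric, the left side is at most
\[
|f(x_u,x_v)-f(x_{u'},x_v)|+|f(x_v,x_{u'})-f(x_{v'},x_{u'})|.
\]
The points $x_u,x_{u'}$ share a cell of $\calP_{i_r}$, and so do $x_v,x_{v'}$. By \eqref{eq:close}, \eqref{eq:check} and the conditional independence of the two subtrees, a conflict has probability at most $4\lambda W^{-\lambda}$, where $\lambda=\lambda(i_r)$.

Let $\deg(u)$ be the number of nodes that conflict with $u$. Fix a path from the root to a leaf, and group the possible conflicts of its nodes by the earlier checkpoint $i=i_r$. By \eqref{eq:check}, a given $i$ is a checkpoint of at most $\lambda(i)$ values of $s$. Each of these contributes at most $2^{2\lambda(i)-1}$ nodes $v$. Since $W\ge128$,
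\begin{equation}\label{eq:deg}
\Expe\sum_{u\text{ on the path}}\deg(u)\le\sum_{i=1}^{H-1}2\lambda(i)^2\,(4/W)^{\lambda(i)}\le\frac H{16}.
\end{equation}

\paragraph{Pruning.}
We use the Caro--Wei selection rule at every depth. Order the nodes of each depth uniformly at random, independently of the labels and of the other depths. Keep a node if it precedes all nodes that conflict with it. A leaf \emph{survives} if every node on its path is kept. Given the labels, this has probability
\[
\prod_u\frac1{1+\deg(u)}\ge\exp\Bigl\{-\sum_u\deg(u)\Bigr\},
\]
where $u$ runs over the path. By Jensen's inequality and \eqref{eq:deg}, the expected number of surviving leaves is at least $2^He^{-H/16}$.

Two leaves whose last common ancestor $z$ has depth $s$ receive the same label with probability $\Expe\,|\calP_s(x_z)|^{-1}=|\calP_s|/n$. By \eqref{eq:cells}, the expected number of pairs of leaves with equal labels is at most one. Hence some outcome has at least $2^He^{-H/16}-1\ge2^{H/2}$ surviving leaves with distinct labels.

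Let $u,v$ be two of these leaves, lying below $z0$ and $z1$ respectively. Their ancestors do not conflict at any checkpoint. Summing over the at most $j$ steps between checkpoints gives
\[
|f(x_u,x_v)-f(x_{z0},x_{z1})|\le2j\eta\le\eps.
\]
The number $f(x_{z0},x_{z1})$ depends only on $z$. Splitting the leaves repeatedly at their last common ancestor shows that their labels form an $\eps$-hierarchical set. \qed

\bigskip
\begin{center}{\large\bf SUPPLEMENTARY MATERIAL}\end{center}

\subsection*{S1\quad Proof of Lemma \ref{lem:fat}}

Suppose that $M$ $\gamma$-shatters a set $Y$ of size $m$ at levels $s$. Let $(\xi_y)_{y\in Y}$ be independent uniform signs. For every choice of signs, some $x$ satisfies $\sum_y\xi_y\{M(x,y)-s(y)-\gamma/2\}\ge m\gamma/2$. Taking expectations,
\[
\frac{m\gamma}2\le\Expe\max_x\sum_y\xi_yM(x,y)\le\frac1k\sum_{v=1}^k\Expe\max_x\sum_y\xi_y\,\sign\bigl(r_v(y)-r_v(x)\bigr).
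\]
In the order of voter $v$, the inner sum is a final partial sum of the signs minus an initial one. By Doob's $L^2$ inequality, its expected maximum is at most $4\sqrt m$. Thus $m\le64/\gamma^2$.

Now suppose that $F$ $\gamma$-shatters a set $Y$ of size $m>256/\gamma^2\ge64$, with the point $x_E$ realizing $E\subset Y$. The vector $(\sign(y-x_E))_{y\in Y}$ takes at most $2m+1$ values. So one value $\sigma$ is shared by at least
\[
\frac{2^m}{2m+1}>2^me^{-m/8}\ge\sum_{i\le m/4}\binom mi
\]
sets $E$, where the last step is Hoeffding's inequality. By the Sauer--Shelah lemma, these sets have all possible traces on some $Y'\subset Y$ with $|Y'|>m/4$. For these sets $F(x_E,y)=\sigma(y)M(x_E,y)$, so $\sigma(y)\ne0$ on $Y'$. Hence $M$ $\gamma$-shatters $Y'$, at level $s(y)$ where $\sigma(y)=1$ and at level $-s(y)-\gamma$ where $\sigma(y)=-1$. This contradicts the first part. \qed

\subsection*{S2\quad Proof of Lemma \ref{lem:hash}}

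We first count the bushy sets of size $m$. Put $p=\lfloor m/R\rfloor$. The projection of such a set is covered by a list of $p$ elements of $\Gamma^{R-1}$, and there are at most $2^{a(R-1)p}\le2^{am}$ lists. Given the list, the set is an $m$-subset of a set of size at most $p2^a$. This leaves at most $(e2^a/R)^m\le2^{am}$ choices. So there are at most $2^{2am}$ bushy sets of size $m$.

Choose $h$ uniformly at random. If $m\ge|Z|$, then $Z$ has at most $2^m$ subsets. A given $m$-set is mapped into a given subset of density less than $2^{-3a}$ with probability at most $2^{-3am}$. The probability that $h$ fails is therefore at most $\sum_{m\ge1}2^{-(a-1)m}<1$. \qed

\subsection*{S3\quad Proof of Lemma \ref{lem:regular}}

We treat the positions $t=T,T-1,\dots,1$ in turn, deleting only whole subtrees of the prefix tree. When $t$ is reached, all remaining prefixes of length $t$ extend to the same number of remaining words.

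Consider a prefix of length $t-1$ with $c$ children. Give it the label $b=\lfloor\log c\rfloor$ if $c\ge R$, and $b=0$ otherwise. Keep exactly $2^b\ge c/R$ of its children. There are at most $A+1$ labels. Let $b_t$ be a label that now carries the most words, and delete the prefixes with other labels. This step keeps at least a fraction $1/\{R(A+1)\}$ of the words, and it preserves the regularity at later positions. \qed

\subsection*{S4\quad Proof of Lemma \ref{lem:position}}

Choose $t$ at random with probability proportional to $b_t$. Every position has probability at most $1/(\beta T)$, so the entropy of $t$ is at least $\ln(\beta T)$.

Let $p_i$ be the probability that \ref{G1} fails at scale $i$. This event is determined by $B_i(t)$. Given $B_i(t)$, the block $B_{i-1}(t)$ has at most $R$ possible values, and at most $R-1$ when \ref{G1} fails. Since $\ln(R-1)\le\ln R-1/R$, the chain rule gives
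\[
\ln(\beta T)\le\ln(T/R^J)+\sum_{i=1}^J\Bigl(\ln R-\frac{p_i}R\Bigr).
\]
As $\beta\ge1/R$, it follows that $\sum_ip_i\le R\ln(1/\beta)\le R\ln R\le\eps J/8$.

In a given $i$-block, the sub-blocks whose positions violate \ref{G2} form a final segment. The first of them has weight at most $a_i$, and the others together have weight less than $(\kappa-1)a_i$. There are $T/R^i$ such blocks, so the positions that violate \ref{G2} at scale $i$ have total weight at most $\kappa AT/R$. Thus \ref{G2} fails at scale $i$ with probability at most $\kappa/(\beta R)=\eps/8$.

The expected number of scales that are not good for $t$ is therefore at most $\eps J/4$. \qed

\subsection*{S5\quad Proof of Lemma \ref{lem:match}}

We use the bounded differences inequality \citep{McD}. If $\varphi$ is a function of $D$ independent variables that changes by at most one when one variable changes, then $\Prob(\varphi\le\Expe\varphi-u)\le e^{-2u^2/D}$ for $u\ge0$. Let $\varphi_s$ be the Hamming distance from a uniform point of $\{0,\dots,Q-1\}^D$ to $Y_s$. Taking $u=\Expe\varphi_s$ gives $2^{-3a}\le\exp\{-2(\Expe\varphi_s)^2/D\}$. By \ref{A1},
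\begin{equation}\label{eq:dist}
\Expe\varphi_s\le2\sqrt{aD}=\frac{2D}{\sqrt K}\le\frac{\eps D}{4g}.
\end{equation}

By rounding, choose rankings $\sigma_1,\dots,\sigma_D:[g]\to[g]$ whose empirical distribution is within $g!/D\le\eps/4$ of $\pi$. Let $z$ be uniform on $\{0,\dots,Q-1\}^D$, and put
\[
z^s_r=z_r+\sigma_r(s)\pmod Q,\qquad s\in[g],\ r\in[D].
\]
Each $z^s$ is uniform. Let $y^s$ be a point of $Y_s$ nearest to $z^s$.

Call $r$ \emph{spoiled} if $z_r\ge Q-g$, or if $y^s_r\ne z^s_r$ for some $s$. By \ref{A1} and \eqref{eq:dist}, the expected number of spoiled coordinates is at most $gD/Q+\eps D/4\le\eps D/2$. Fix a value of $z$ with at most this many. At every other coordinate, $y^s_r=z_r+\sigma_r(s)$ as integers, so there are no ties and the ranking is $\sigma_r$. The resulting law is within $\eps/2+\eps/4$ of $\pi$. \qed

\subsection*{S6\quad Proof of Lemma \ref{lem:partition}}

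Put $\Delta=2(L+1)\gamma$, so that $2\Delta\le8L\gamma=\eta$. Fix $P\subset V$. A \emph{witness} for a nonempty set $U\subset V$ is a pair $(Y,s)$, with $Y\subset P$ and $s:Y\to\gamma\mathbb Z$, such that $Y$ is $\gamma$-shattered at levels $s$ using only points $x\in U$. The empty set gives one witness. Let $\Phi(U)$ be the number of witnesses. Each has $|Y|\le d$, and each level has at most $3/\gamma$ possible values. Hence
\begin{equation}\label{eq:phi-up}
\Phi(U)\le(1+3|P|/\gamma)^d.
\end{equation}

Call $U$ \emph{separated on $P$} if $\max_{y\in P}|f(x,y)-f(x',y)|>\Delta$ for all distinct $x,x'\in U$. We claim that such a set satisfies
\begin{equation}\label{eq:phi-low}
\Phi(U)\ge|U|^{1/2}.
\end{equation}
This is clear for $|U|=1$, and we proceed by induction. If $|U|\ge2$, there is $y\in P$ at which the values $f(x,y)$, $x\in U$, have range greater than $\Delta$. Let $\mu$ be a median of these values. Replacing $f$ by $-f$ does not change $\Phi$, so we may assume that the largest value exceeds $\mu+(L+1)\gamma$.

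Let $s_0$ be the least multiple of $\gamma$ with $s_0\ge\mu$, and put $s_i=s_0+i\gamma$. Let $p_i$ be the fraction of $x\in U$ with $f(x,y)>s_i$. Then $p_0\le1/2$ and $p_L\ge1/n\ge2^{-2^L}$. So there is $i<L$ with $p_{i+1}\ge p_i^2$. The sets
\[
U_-=\{x\in U:f(x,y)\le s_i\},\qquad U_+=\{x\in U:f(x,y)>s_{i+1}\}
\]
are nonempty and disjoint.

A witness for $U_-$ that contains $y$ has $s(y)<s_i$, while one for $U_+$ has $s(y)>s_i$. A witness for both sets therefore omits $y$. Adding $y$ to it at level $s_i$ gives a witness for $U$ that is a witness for neither. Consequently
\[
\Phi(U)\ge\Phi(U_-)+\Phi(U_+)\ge|U|^{1/2}\bigl(\sqrt{1-p_i}+\sqrt{p_{i+1}}\bigr)\ge|U|^{1/2},
\]
which proves \eqref{eq:phi-low}.

Now call $x,x'$ \emph{far} if $\nu\{y:|f(x,y)-f(x',y)|>\Delta\}>1/w$. Suppose that $U$ is a set of $w^{10d}+1$ pairwise far points. Let $P$ consist of $w^3$ independent samples from $\nu$. Since $d\le w$ and $w\ge128$, the probability that $U$ is not separated on $P$ is at most
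\[
w^{20d}e^{-w^2}\le\exp(20w\ln w-w^2)<1.
\]
For a separating $P$, the bounds \eqref{eq:phi-up}, \eqref{eq:phi-low} and $1/\gamma\le w$ give $|U|^{1/2}\le(4w^4)^d\le w^{5d}$, a contradiction.

A maximal set of pairwise far points thus has at most $w^{10d}$ elements. Assign every point of $V$ to an element of this set from which it is not far. If $x$ and $x'$ are assigned to the same element, then $|f(x,y)-f(x',y)|\le2\Delta\le\eta$ outside a set of $\nu$-measure at most $2/w$. \qed

\end{document}
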